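\documentclass[11pt,letterpaper]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Ito}{It\^o}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\Hs}{\mathscr H}
\newcommand{\Dy}{\mathcal D}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
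\title[The soliton gas in the wake of a stochastic KdV soliton]{The soliton gas in the wake of a KdV soliton\\ under multiplicative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
A Korteweg--de Vries soliton driven by homogeneous multiplicative \Ito\ noise of size $\eps$ leaves a wake that is small in $H^1$. We prove that this wake contains a gas of new solitons, a phenomenon predicted by Garnier, and we determine its law. Up to time $\eps^{-2}$ divided by a power of $\log(1/\eps)$, the negative eigenvalues of the Lax operator above the ground state agree with those of a Schr\"odinger operator with a white-noise potential on the interval swept by the soliton. The comparison is pathwise, with error $o(\eps^{4/3})$ uniformly in time and in the index of the eigenvalue. Consequently, by a time $t\gg\eps^{-2/3}$ in this window the noise has created of order $\eps^{2/3}t$ solitons with speeds of order $\eps^{4/3}$. Their speed distribution is given by Airy functions, and the fastest ones form a Poisson process. The main estimate is a uniform bound for the logarithm of the diagonal Green's function of the wake, proved by induction on scales from a positive conserved density at the level of $H^{-2}$.
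\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{From the primary soliton to its wake}
Let $u$ solve the \Ito\ equation
\begin{equation}\label{eq:skdv}
 \dd u+\Big(u_{xxx}+\frac12\partial_x(u^2)\Big)\dd t=\eps u\phi\dd\mathcal W_t,
 \qquad u(0)=Q_{c_0},\qquad Q_c(y)=3c\sech^2\Big(\frac{\sqrt c}2y\Big),
\end{equation}
for $x\in\R$. The process $\mathcal W$ is a cylindrical Brownian motion on $L^2(\R)$, the operator $\phi$ is convolution with a kernel $k$, and $\eps>0$ is small.

The deterministic flow preserves the spectrum of
\[
 \Hs(u)=-\partial_x^2-\tfrac16u .
\]
A negative eigenvalue $\lambda$ represents a soliton of speed $-4\lambda$; for rapidly decaying data it eventually separates from the solution as a translate of $Q_{-4\lambda}$ \cite{GGKM,Lax,ES}. We use the word \emph{soliton} in this spectral sense. Let $\lambda_0(t)\le\lambda_1(t)\le\dots\le0$ be the min--max values of $\Hs(u(t))$, that is, its negative eigenvalues followed by zeros, and put
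\[
 C_j(t)=-4\lambda_j(t).
\]
Initially $C_0=c_0$ and $C_j=0$ for $j\ge1$.

The rigorous theory of \eqref{eq:skdv} describes the primary soliton \cite{dBD09,WH26,HZ}. In particular, Holmer and Zhang \cite{HZ} approximate $C_0$ and the soliton position by a closed SDE for $t=o(\eps^{-2})$. The rest of the solution enters these results as a small remainder. Garnier \cite{Gar} predicted that this remainder is not pure radiation: a randomly perturbed KdV soliton should emit a gas of small solitons. Our purpose is to prove this for \eqref{eq:skdv} and to identify all the speeds $C_j$, $j\ge1$.

The answer is suggested by a mass balance. To leading order the noise changes $\int u$ by $\eps\ip{Q_c}{\phi\dd\mathcal W}$, and it changes the soliton mass $12\sqrt c$ by $\eps\ip{Q_c^2/3c}{\phi\dd\mathcal W}$. The difference is left at the current position of the soliton. Since the soliton moves, independent increments are left at different places, and on long scales they form a white noise. Accordingly, define
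\begin{equation}\label{eq:ell}
 f_0=Q_{c_0}-\frac{Q_{c_0}^2}{3c_0}=Q_{c_0}\tanh^2\Big(\frac{\sqrt{c_0}}2y\Big),\qquad
 \sigma=\frac16\norm{\phi^*f_0}_2,\qquad
 \ell=\Big(\frac{c_0}{\eps^2\sigma^2}\Big)^{1/3}.
\end{equation}
For $0\ne k\in L^1$ we have $\sigma>0$, because $\widehat k\ne0$ on an interval and $\widehat{f_0}$ is analytic. Thus $\ell\asymp\eps^{-2/3}$.

\subsection{Main theorem and the time window}
Given a standard Brownian motion $b$ and $L\ge0$, the \emph{Anderson Hamiltonian} $-\partial_y^2+\mathbf1_{[0,L]}\,b'$ on $L^2(\R)$ is defined by the form
\begin{equation}\label{eq:anderson}
 \mathfrak a_L(\varphi)=\int_\R(\varphi')^2\dd y+\int_0^L\varphi^2\dd b,\qquad\varphi\in H^1(\R).
\end{equation}
The last integral is defined pathwise by integration by parts. Let $\mu_1(L)\le\mu_2(L)\le\dots\le0$ be its min--max values. Write
\[
 \Lambda=\log(1/\eps),\qquad S=\eps^2T,\qquad T_\eps=\eps^{-2}\Lambda^{-108}.
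\]
The kernel $k$ is subject to the hypothesis of \cite{HZ}, recalled in Assumption~\ref{ass:noise}.

\begin{theorem}[Spectrum of the wake]\label{thm:main}
For each small $\eps$ there is a standard Brownian motion $b$, defined on the probability space of \eqref{eq:skdv} by \eqref{eq:b}, with the following property. If $\eps^{-3/2}\le T\le T_\eps$, then
\begin{equation}\label{eq:main}
 \sup_{0\le t\le T}\ \sup_{j\ge1}\ \big|\ell^2\lambda_j(t)-\mu_j(c_0t/\ell)\big|\le\Lambda^8S^{1/12}
\end{equation}
with probability tending to one as $\eps\to0$, uniformly in $T$. The right side is at most $1/\Lambda$.
\end{theorem}

The proof is completed in Section~\ref{sec:spectral}. The estimate covers all short times, and there is no stopping time in its statement. For example, on the time scale $\ell\asymp\eps^{-2/3}$ it shows that the process $(\ell^2C_j(L\ell/c_0))_{j\ge1}$, indexed by $L$, converges in law to $(-4\mu_j(L))_{j\ge1}$. This is the scale on which the first secondary solitons reach speeds of order $\eps^{4/3}$.

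The window agrees with that of \cite{HZ} up to a power of the logarithm, which we have not optimized. We do not treat $t\asymp\eps^{-2}$, and we do not expect \eqref{eq:main} to hold there. At that time the primary speed has changed by order one, the action of the noise on the wake is no longer negligible, and waves of length $\ell$ have reached their nonlinear time $\ell^3$.

\subsection{Number and speeds of the secondary solitons}
For $\theta>0$ put
\begin{equation}\label{eq:airy}
 \mathcal N(\theta)=\frac{2^{-1/3}\pi^{-2}}{\mathrm{Ai}^2(2^{-4/3}\theta)+\mathrm{Bi}^2(2^{-4/3}\theta)}
 =\Big(\sqrt{2\pi}\int_0^\infty x^{-1/2}e^{\theta x/2-x^3/6}\dd x\Big)^{-1}.
\end{equation}
Let $a_L\sim(\frac38\log L)^{2/3}$ be the centering constant of \cite{McK,DL} for the ground state of the Anderson Hamiltonian on $[0,L]$.

\begin{corollary}[Law of the gas]\label{cor:gas}
Let $t=t(\eps)\le T_\eps$ satisfy $\eps^{2/3}t\to\infty$, and put $L=c_0t/\ell$.
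\begin{enumerate}
\item For every $\theta>0$,
\[
 \frac1L\,\#\{j\ge1:\ C_j(t)>\theta\ell^{-2}\}\longrightarrow\mathcal N(\theta)\quad\text{in probability}.
\]
\item The sequence $\big(\sqrt{a_L}\,(4a_L-\ell^2C_j(t))\big)_{j\ge1}$ converges in law, in the product topology, to the ordered points of a Poisson process on $\R$ with intensity $e^x\dd x$. In particular,
\[
 \frac{C_1(t)}{\big(3\eps^2\sigma^2c_0^{-1}\log L\big)^{2/3}}\longrightarrow1\quad\text{in probability}.
\]
\end{enumerate}
\end{corollary}

At $t=T_\eps$ the single initial soliton has therefore produced at least $\eps^{-4/3+o(1)}$ new ones. Their number per unit length is of order $1/\ell$ and their width is of order $\ell$, so the gas is dense. Their total mass $\sum_{j\ge1}12\sqrt{C_j}$ is at least of order $\eps^{4/3}t$. It diverges for $t\gg\eps^{-4/3}$, although the $H^1$ norm of the wake tends to zero. After rescaling by $\ell$, the law of the gas depends on neither $k$ nor $c_0$.

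\subsection{Stochastic KdV and soliton production}
De Bouard and Debussche established random modulation of the soliton for additive and multiplicative noise \cite{dBD07,dBD09}. They also proved a Gaussian limit for the remainder on fixed time intervals. Westdorp and Hupkes derived effective amplitude equations \cite{WH24} and proved stability in exponentially weighted spaces \cite{WH26}. Holmer and Zhang \cite{HZ} introduced the speed $C_0$ into this analysis and obtained a joint approximation of speed and position. We use their modulation equations and remainder estimates, collected in Proposition~\ref{prop:HZ}. These estimates control a weighted norm that decays behind the soliton, and the global $H^1$ norm. Neither determines eigenvalues of size $\eps^{4/3}$.

The shelf behind a perturbed KdV soliton, and the mass balance leading to $f_0$, go back to Karpman and Maslov \cite{KM} and Kaup and Newell \cite{KN}. Garnier \cite{Gar} combined the perturbation theory of the inverse scattering transform with diffusion approximation, and found the emission of a soliton gas for several kinds of random perturbation. We are not aware of an earlier proof for the stochastic PDE, or of an earlier identification of the law of the gas. Fedrizzi \cite{Fed} studied the effect on the spectrum of rapidly oscillating random perturbations of the initial data. The kinetic theory of soliton gases begins with Zakharov \cite{Zak}; see \cite{El} for a survey. There the gas is given, whereas here it is produced by the dynamics.

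\subsection{Green's functions and white-noise potentials}
Killip and Vi\c san \cite{KV} made the diagonal Green's function $g$ of the Lax operator the basic unknown for rough KdV solutions. The identities for $g$ used below are classical or come from their paper, and our density \eqref{eq:rho} is essentially their $H^{-1}$ density. Its use for local smoothing follows \cite{Kato,BK,KV}. Ifrim and Laurens \cite{IL} adapted this method to perturbed equations. Killip, Murphy, and Vi\c san \cite{KMV} used Green's functions to prove that KdV on the line preserves white noise; that theorem is not needed here.

The density of states of the Anderson Hamiltonian was computed by Frisch and Lloyd \cite{FL} and Halperin \cite{Hal}, and rigorously by Fukushima and Nakao \cite{FN}. McKean \cite{McK} found the Gumbel law of its ground state, and Dumaz and Labb\'e \cite{DL} proved Poisson statistics at the bottom of the spectrum. Corollary~\ref{cor:gas} combines their results with Theorem~\ref{thm:main}.

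\subsection{Method and organization}
The difficulty is that the wake is long. The perturbation series for $g$ at energy $-\kappa^2$ requires smallness of a global $H^{-1}$ norm. For white noise of intensity $\eps^2$ on a length $T$, this means $\kappa\gg S^{1/2}$, while we need $\kappa$ close to $\eps^{2/3}$. Moreover, waves of frequency $N$ travel a distance $N^2T$ and could refocus.

We work with $\chi=\log(2\kappa g)$. The density $\cosh\chi-1$ is nonnegative and conserved, and its flux controls $(\chi')^2$. At $\kappa=N$, the normalized amount of this density within distance $N^2T$ of any point is of order $S$, up to logarithms, for every $N$. We prove this by bounding the flux at one scale by a small multiple of the flux at a finer scale. An exact formula for $\partial_\kappa\chi$ then shows that $\chi$ is uniformly small. Finally, a Liouville transformation replaces the wake by the potential $-2\kappa^2\sinh\chi$. This is again a conserved density, and it can be compared directly with white noise.

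Section~\ref{sec:setting} derives a forced KdV equation for the wake. Sections~\ref{sec:green} and~\ref{sec:balance} give the identities for $\chi$ and their stochastic forms. Section~\ref{sec:local} contains the induction on scales, and Section~\ref{sec:white} identifies the effective potential. Section~\ref{sec:spectral} proves the theorem and Section~\ref{sec:statistics} the corollary.

\subsection{Statement of use of AI}
The results and the text of this paper were produced by an AI system. No numerical experiments were used.

\section{Setting and stochastic preliminaries}\label{sec:setting}

\subsection{Noise and scales}
\begin{assumption}\label{ass:noise}
The kernel $k\in L^1(\R)$ is real and nonzero, and for some $\mu>0$ we have $e^{\mu|x|}k^{(j)}\in L^2(\R)$ for $j=0,1,2$.
\end{assumption}
Write $\mathcal W=\sum_jW^je_j$, where $(e_j)$ is an orthonormal basis of $L^2$. The operator $\phi$ is bounded on $L^2$, and $\sum_j\phi e_j(x)\phi e_j(y)=\Gamma(x-y)$ with $\Gamma\in L^1\cap L^\infty$.

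Throughout, $\eps^{-3/2}\le T\le T_\eps$ and $\eps$ is sufficiently small. Constants $C$ depend only on $c_0$ and $k$. \emph{With high probability} means with probability tending to one, uniformly in $T$. A prime denotes a spatial derivative. Put
\[
 \nu=\Lambda S,\qquad\eta=\Lambda^4\nu^{1/2},\qquad\kappa_0=(\Lambda T)^{-1/3},\qquad
 \Dy=\{2^n\kappa_0:n\ge0\}\cap(0,1],\qquad R_N=\Lambda N^2T .
\]
The set $\Dy$ has at most $C\Lambda$ elements. For $N\in\Dy$ we will repeatedly use
\begin{equation}\label{eq:scales}
\begin{gathered}
 \eps^{1/2}\le\nu\le\Lambda^{-107},\qquad \kappa_0=\eps^{2/3}\nu^{-1/3}\le\nu,\qquad
 \eps\le\nu\kappa_0,\qquad\Lambda^5\nu\le\eta\le\Lambda^{-49},\\
 R_N\ge R_{\kappa_0}=1/\kappa_0\ge1/N,\qquad \eps^2R_N=\nu N^2 .
\end{gathered}
\end{equation}

\subsection{The modulation estimates}
We quote the following from \cite[Proposition~5.4, Lemma~7.1, Corollary~7.5, Proposition~8.2, Theorem~8.3]{HZ}.

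\begin{proposition}[Holmer--Zhang]\label{prop:HZ}
There is $\beta\in(0,1]$ such that $u$ and $e^{\beta x}u$ have continuous paths in $H^1$, and there are a stopping time $\tau_{\rm P}$ and continuous adapted processes $a,c$, starting from $0,c_0$, with the following properties. Put $v=u(\cdot+a)-Q_c$ and $r=\norm{e^{\beta y}v}_{H^1}$. Up to $\tau_{\rm P}$, the speed $c$ lies in a fixed compact subset of $(16\beta^2,\infty)$, and
\[
 \dd a=(c+d_a)\dd t+\eps\ip{n_a}{\dd\mathcal W},\qquad
 \dd c=d_c\dd t+\eps\ip{n_c}{\dd\mathcal W},
\]
\[
 |d_a|+|d_c|\le C(r^2+\eps^2),\qquad\norm{n_a}_2+\norm{n_c}_2\le C,\qquad
 \Big\|n_c-\frac{\phi^*Q_c^2(\cdot-a)}{18\sqrt c}\Big\|_2\le Cr .
\]
Moreover, $\tau_{\rm P}>T$ with high probability, and for $h>0$
\[
 \E\sup_{t\le T\wedge\tau_{\rm P}}\norm v_{H^1}^2\le CS,\qquad
 \Prob\Big(\sup_{t\le T\wedge\tau_{\rm P}}r^2\ge h\Big)\le CTe^{-h/(C\eps^2)} .
\]
\end{proposition}

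\subsection{The equation for the wake}
In the laboratory frame define
\[
 w=-\tfrac16\big(u-Q_c(\cdot-a)\big),\qquad X(t)=\int_0^tc\dd s,\qquad
 \omega=e^{-\beta|x-a|},\qquad m^2=w^2+\omega^2,
\]
and, for $N\in\Dy$, let $I_N=\int e^{\beta N(x-X)}w^2\dd x$. Let $\tau_0$ be the minimum of $T$, $\tau_{\rm P}$, and the first time at which equality holds in one of the bounds
\begin{equation}\label{eq:tau0}
 r\le\eps\Lambda,\qquad\norm w_{H^1}^2\le\nu,\qquad|c-c_0|+|a-X|\le\nu^{1/2},\qquad
 I_N\le\eps^2\Lambda^3/N\quad(N\in\Dy).
\end{equation}
Since $\dot X\ge c_0/2$ and $|a-X|\le1$ up to $\tau_0$,
\begin{equation}\label{eq:passage}
 \sup_x\int_0^{\tau_0}\omega(t,x)^\theta\dd t\le C/\theta\qquad(0<\theta\le1).
\end{equation}

\begin{lemma}[Forced KdV equation]\label{lem:wake}
Up to $\tau_0$ we have $w(0)=0$ and
\begin{equation}\label{eq:wake}
 \dd w=(-w'''+6ww'+F'+F_0)\dd t+\eps\sum_jh_j\dd W^j,\qquad h_j=w\phi e_j+\zeta_j,
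\end{equation}
where $F=-Q_c(\cdot-a)w$ and
\begin{equation}\label{eq:forcing}
 |F|\le C\eps\Lambda\omega^3,\qquad|F_0|\le C\eps^2\Lambda^2\omega^3,\qquad
 \Big(\sum_j\zeta_j^2\Big)^{1/2}\le C\omega^3 .
\end{equation}
The mass of the source satisfies
\begin{equation}\label{eq:source-mass}
 \Big\|\sum_j\Big(\int\zeta_j\dd x\Big)e_j+\frac16\phi^*f_0(\cdot-a)\Big\|_2\le C\eta .
\end{equation}
For every measurable $f\ge0$,
\begin{equation}\label{eq:cov}
 \iint f(x)f(y)\Big|\sum_jh_j(x)h_j(y)\Big|\dd x\dd y\le C\int f^2m^2\dd x .
\end{equation}
\end{lemma}
\begin{proof}
Write $Q=Q_c(\cdot-a)$. Apply \Ito's formula to $Q$, subtract the result from \eqref{eq:skdv}, and use $Q'''+QQ'=cQ'$. This gives \eqref{eq:wake} with
\[
 \zeta_j=-\tfrac16\big(Q\phi e_j+Q'\ip{n_a}{e_j}-\partial_cQ\ip{n_c}{e_j}\big).
\]
The function $F_0$ is a linear combination of $d_aQ'$, $d_c\partial_cQ$, and second derivatives of $Q$ in $(x,c)$ with coefficients $O(\eps^2)$. Since $\sqrt c>4\beta$, all these profiles are $O(\omega^4)$. Also $|w|\le Cr/\omega$. This proves \eqref{eq:forcing}.

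Next, $\int Q'=0$ and $\int\partial_cQ=6/\sqrt c$. Hence
\[
 \sum_j\Big(\int\zeta_j\Big)e_j=-\tfrac16\big(\phi^*Q-6c^{-1/2}n_c\big)
 =-\tfrac16\phi^*\big(Q-Q^2/3c\big)+O_{L^2}(r),
\]
and \eqref{eq:source-mass} follows from \eqref{eq:tau0}.

For \eqref{eq:cov}, expand the product. The term $w(x)w(y)\Gamma(x-y)$ contributes $C\norm{fw}_2^2$ by Young's inequality. The function $x\mapsto\sum_j\phi e_j(x)\zeta_j(y)$ has $L^2$ norm at most $C\omega(y)^3$. So the mixed terms contribute $C\norm{fw}_2\int f\omega^3$, and the last term contributes $C(\int f\omega^3)^2$. Finally, $\int f\omega^3\le C\norm{f\omega}_2$.
\end{proof}

\begin{lemma}[Control near the front]\label{lem:front}
With high probability $\tau_0=T$.
\end{lemma}
\begin{proof}
Proposition~\ref{prop:HZ} and Markov's inequality handle $\tau_{\rm P}$ and the first two bounds in \eqref{eq:tau0}. The drifts of $c-c_0$ and $a-X$ accumulate to at most $C\Lambda\nu\ll\nu^{1/2}$. Their martingale parts have brackets at most $CS=C\nu/\Lambda$. Doob's inequality handles the third bound.

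Fix $N\in\Dy$ and write $\gamma=\beta N$, $I=I_N$, and $\Phi=e^{\gamma(x-X)}$. The weighted $L^2$ identity for \eqref{eq:wake} follows by spatial mollification, since $w$ and $e^{\beta x}w$ are continuous in $H^1$. Its KdV and transport terms are
\[
 \int\Phi\big[(\gamma^3-\gamma c)w^2-3\gamma(w')^2-4\gamma w^3\big]\le-\tfrac12c_0\gamma I ,
\]
because $\gamma^2<c/16$ and $\norm w_\infty^2\le\nu$. The term $F'$ contributes $\int\Phi(\gamma Q-Q')w^2=O(r^2)$. The term $F_0$ and the \Ito\ correction contribute $O(\eps^2(I+1))$. The martingale part has bracket density at most
\[
 C\eps^2\Big(\norm{\phi^*(\Phi w^2)}_2^2+\Big(\int\Phi|w|\omega^3\Big)^2\Big)\le C\eps^2(I^2+\eps^2\Lambda^2).
\]
Put $\theta=N/(\eps^2\Lambda)$. Up to $\tau_0$ we have $\theta I\le\Lambda^2$, and $\eps^2\Lambda^2\ll N$. The drift of $e^{\theta I}$ is therefore at most
\[
 \theta e^{\theta I}\big(-\tfrac14c_0\gamma I+C\eps^2\Lambda^2\big)\le C\Lambda e^{C\Lambda},
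\]
since the bracket on the left is negative unless $\theta I\le C\Lambda$. Thus $\theta I(\tau_0)=\Lambda^2$ has probability at most $e^{-\Lambda^2}(1+CT\Lambda e^{C\Lambda})$. Sum over $N\in\Dy$.
\end{proof}

\subsection{A maximal inequality for countably many martingales}
\begin{lemma}\label{lem:max}
Let $(M_i)_{i\in\Z}$ be continuous martingales starting at zero. Suppose that almost surely $\sup_i[M_i]_\infty\le\varrho^2$ and $\sum_i[M_i]_\infty\le1$, where $\varrho\ge\eps^2$ is deterministic. Then
\[
 \Prob\Big(\sup_i\sup_t|M_i(t)|>\Lambda\varrho\Big)\le\eps^{-4}e^{-\Lambda^2/C}.
\]
\end{lemma}
\begin{proof}
For continuous martingales and $p\ge2$, the Burkholder--Davis--Gundy constant is $O(\sqrt p)$ \cite{Dav}. Hence $\sum_i\E\sup_t|M_i|^p\le(Cp)^{p/2}\varrho^{p-2}$. Apply Markov's inequality with $p=\Lambda^2/(eC)$.
\end{proof}

\section{The logarithmic Green's function}\label{sec:green}

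This section is deterministic. Let $w\in H^1$ be real, put $H_w=-\partial_x^2+w$, and let $\kappa>0$ be such that $H_w+\kappa^2$ is positive and invertible. Let $G(x,y)$ be the kernel of the inverse, and define
\[
 g(x)=G(x,x),\qquad\chi=\chi_\kappa=\log(2\kappa g),\qquad
 E(x,y)=\exp\Big(-2\kappa\Big|\int_x^ye^{-\chi}\Big|\Big).
\]
The set of such pairs $(w,\kappa)$ is open. By the resolvent expansion, $\chi\in H^3$ depends smoothly on $(w,\kappa)$; compare \cite[Section~2]{KV}.

\subsection{Exact identities}
\begin{lemma}\label{lem:identities}
We have
\begin{gather}
 G(x,y)^2=g(x)g(y)E(x,y),\qquad
 w=\tfrac12\chi''+\tfrac14(\chi')^2+\kappa^2(e^{-2\chi}-1),\label{eq:G}\\
 \kappa\,\partial_\kappa\chi(x)=-2\kappa\int\sinh\chi(y)\,E(x,y)\dd y .\label{eq:scale}
\end{gather}
For $\varphi\in H^1$ and $\psi=e^{\chi/2}\varphi$,
\begin{equation}\label{eq:liouville}
 \int(\psi')^2+w\psi^2=\int e^\chi(\varphi')^2-2\kappa^2\sinh\chi\;\varphi^2 .
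\end{equation}
For Schwartz solutions of $w_t=-w'''+6ww'$ we have $\partial_te^{\pm\chi}=\big(-(e^{\pm\chi})''+J_\pm\big)'$, where
\begin{equation}\label{eq:J}
\begin{aligned}
 J_+&=\tfrac32(\chi')^2e^{\chi}-12\kappa^2(\cosh\chi-1),\\
 J_-&=\tfrac32(\chi')^2e^{-\chi}+\kappa^2(2e^{-3\chi}-6e^{-\chi}+4).
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Let $\psi_\pm$ be the positive solutions of $(H_w+\kappa^2)\psi=0$ that decay at $\pm\infty$, with Wronskian one. Then $g=\psi_+\psi_-$ and $\psi_\pm'/\psi_\pm=\chi'/2\mp\kappa e^{-\chi}$. Both formulas in \eqref{eq:G} follow, the second from the Riccati equation.

Since $\partial_\kappa g=-2\kappa\int G^2\dd y$, we get $\kappa\partial_\kappa\chi=1-\kappa\int e^{\chi(y)}E\dd y$. Direct integration gives $\kappa\int e^{-\chi(y)}E\dd y=1$, and \eqref{eq:scale} follows. For \eqref{eq:liouville}, integration by parts yields
\[
 \int(\psi')^2=\int e^\chi\big[(\varphi')^2-(\tfrac12\chi''+\tfrac14(\chi')^2)\varphi^2\big];
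\]
now use \eqref{eq:G}.

The Lax equation gives $g_t=2wg'-2w'g-4\kappa^2g'$ \cite[Section~3]{KV}, first for large $\kappa$ and then by analyticity. As a product of solutions, $g$ satisfies $g'''=4(w+\kappa^2)g'+2w'g$. Therefore
\[
 g_t=(2g''-6wg-12\kappa^2g)',\qquad(1/g)_t=\big((2w-4\kappa^2)/g\big)'.
\]
Substituting \eqref{eq:G} for $w$ gives \eqref{eq:J}.
\end{proof}

We use the three densities
\begin{equation}\label{eq:Theta}
 \Theta(\chi)\in\{\cosh\chi-1,\ \ e^{-\chi}-1,\ \ -2\sinh\chi\},
\end{equation}
and denote the corresponding linear combination of $J_\pm$ by $J_\Theta$. The terms of $J_\pm$ without derivatives vanish to second order at $\chi=0$. Hence, where $|\chi|\le1/2$,
\begin{equation}\label{eq:Jbounds}
 |J_\Theta|\le C\big((\chi')^2+\kappa^2\chi^2\big),\qquad
 J_{\cosh-1}\ge(\chi')^2-C\kappa^2\chi^2 .
\end{equation}
We also record the following consequence of \eqref{eq:G}:
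\begin{equation}\label{eq:rho}
 \rho:=w-2\kappa^2(e^{-\chi}-1)=\tfrac12\chi''+\tfrac14(\chi')^2+\kappa^2(e^{-\chi}-1)^2 .
\end{equation}

\subsection{Pointwise bounds}
Put $K_\kappa(x)=\kappa e^{-\kappa|x|}$. The next lemma assumes no smallness of $w$.

\begin{lemma}\label{lem:pointwise}
If $\norm\chi_\infty\le1/2$, then $H_w+\kappa^2\ge\kappa^2/e$, and
\begin{gather}
 E(x,y)\le e^{-\frac65\kappa|x-y|},\qquad G(x,y)\le C\kappa^{-1}e^{-\kappa|x-y|/2},\label{eq:decay}\\
 |\kappa\partial_\kappa\chi|+|\partial_\kappa\chi'|\le CK_\kappa*|\chi|,\label{eq:scale-bound}\\
 \kappa^2|\chi|+\kappa|\chi'|\le CK_\kappa*|w| .\label{eq:chi-w}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:liouville}, the form of $H_w+\kappa^2$ is $\int e^\chi(\varphi')^2+\kappa^2e^{-2\chi}\psi^2$. This gives the lower bound. The estimates \eqref{eq:decay} follow from $2e^{-1/2}>6/5$, and \eqref{eq:scale-bound} follows from \eqref{eq:scale} and $|\partial_xE|\le C\kappa E$.

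Let $G_0(x,y)=e^{-\kappa|x-y|}/2\kappa$ and $g_0=1/2\kappa$. The resolvent identity reads
\[
 g(x)-g_0=-\int G(x,y)G_0(x,y)w(y)\dd y,
\]
and it gives the bound for $\chi$. Differentiate it, using $\partial_xG=(\chi'(x)/2\pm\kappa e^{-\chi(x)})G$. The result is $g'=\frac12\chi'(g-g_0)+O(\kappa^{-2}K_\kappa*|w|)$. Since $g'=g\chi'$, we obtain $(g+g_0)|\chi'|\le C\kappa^{-2}K_\kappa*|w|$.
\end{proof}

\section{Localized stochastic balance laws}\label{sec:balance}

\subsection{The bootstrap stop and local norms}
From now on $\chi_\kappa$ is computed from the wake $w(t)$. Let $\tau$ be the minimum of $\tau_0$ and the first time $t$ at which equality holds in one of the bounds
\begin{equation}\label{eq:tau}
 \sup_{\kappa\ge\kappa_0}\norm{\chi_\kappa(t)}_\infty\le\eta,\qquad
 \sup_{z\in\R}\ \kappa_0\int_0^t\!\!\int_z^{z+1/\kappa_0}w^2\dd x\dd s\le\Lambda\eta .
\end{equation}
Both left sides vanish at $t=0$ and are continuous as long as $H_w+\kappa_0^2$ is positive and invertible. For the first, note that the Neumann series gives $\norm{\chi_\kappa}_\infty\le C\kappa^{-2}$ for large $\kappa$. By Lemma~\ref{lem:pointwise}, positivity cannot be lost while the first bound holds. Thus $\tau$ is a well-defined stopping time, and Section~\ref{sec:green} applies on $[0,\tau]$ for all $\kappa\ge\kappa_0$.

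For $f\ge0$ on $[0,\tau]\times\R$ and $R>0$, define
\[
 [f]_R=\sup_{t\le\tau}\sup_z\int_z^{z+R}f\dd x,\qquad
 \av f_R=\sup_z\frac1R\int_0^\tau\!\!\int_z^{z+R}f\dd x\dd t .
\]
Convolution with $K_\kappa$ increases either quantity by a factor of at most two. For $R\le R'$,
\begin{equation}\label{eq:norms}
 \av f_R\le\frac TR[f]_R,\qquad\av f_{R'}\le2\av f_R,\qquad[f]_R\le[f]_{R'} .
\end{equation}
By \eqref{eq:passage} and \eqref{eq:tau},
\begin{equation}\label{eq:m}
 \av{m^2}_{R_N}\le C\qquad(N\in\Dy).
\end{equation}

\subsection{The balance laws}
A \emph{weight at scale $N$} is a smooth function $\Phi$ with $0\le\Phi\le1$ and $\norm{\Phi'}_1\le2$, supported in an interval of length $20R_N$.

\begin{proposition}\label{prop:balance}
Let $N\in\Dy$ and $\chi=\chi_N$. Let $\Phi$ be a weight at scale $N$, and let $\Theta$ be as in \eqref{eq:Theta}. For $t\le\tau$,
\begin{equation}\label{eq:balance}
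 N^2\int\Phi\,\Theta(\chi(t))=N^2\int_0^t\!\!\int\big(\Phi'''\Theta(\chi)-\Phi'J_\Theta\big)+\mathcal R(t)+\M(t),
 \qquad|\mathcal R|\le C\Lambda^3\nu N .
\end{equation}
Here $\M=\eps\sum_j\int\ip\G{h_j}\dd W^j$, where, with $\dot\Theta=\mathrm d\Theta/\mathrm d\chi$,
\begin{equation}\label{eq:gradient}
 \G(y)=-\frac N2e^{\chi(y)}\int\Phi(x)\dot\Theta(\chi(x))E(x,y)\dd x .
\end{equation}
We have $[\M]_\tau\le C\nu N^2$, and $[\M]_\tau\le C\eta^2\nu N^2$ if $\Theta=\cosh-1$. Formula \eqref{eq:balance} and the first bracket bound also hold with $N^2\Theta(\chi)$, $N^2J_\Theta$, and $\G$ replaced by $w$, $3w^2$, and $\Phi$.
\end{proposition}
\begin{proof}
Write $K=K_N$ and $\mathcal F(w)=N^2\int\Phi\Theta(\chi)$. The resolvent identity gives
\[
 Dg[h](x)=-\int G(x,y)^2h(y)\dd y,\qquad
 D^2g[h,h](x)=2\iint G(x,y)G(y,y')G(y',x)h(y)h(y')\dd y\dd y'.
\]
By \eqref{eq:G}, the $L^2$ gradient of $\mathcal F$ is $\G$. Since $\partial_yE=-e^{\chi(x)-\chi(y)}\partial_xE$, integration by parts gives
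\[
 \G'(y)=\chi'(y)\G(y)-\frac N2\int\big(\Phi\dot\Theta(\chi)e^\chi\big)'(x)\,E(x,y)\dd x .
\]
In particular $\G\in H^2$ depends continuously on $w\in H^1$, and
\begin{equation}\label{eq:Gbounds}
 |\G|\le C\norm{\dot\Theta(\chi)}_\infty K*\Phi,\qquad
 |\G'|\le C\big(|\chi'|\,K*\Phi+K*(\Phi|\chi'|)+K*|\Phi'|\big).
\end{equation}

The drift in \eqref{eq:wake} is continuous with values in $H^{-2}$, and the noise coefficient is Hilbert--Schmidt into $H^1$. Apply \Ito's formula to $\mathcal F$ evaluated at a spatial mollification of $w$, and remove the mollifier. The drift term converges because $\G$ is continuous into $H^2$. The martingale and trace terms converge because $\mathcal F$ is smooth on its open domain in $H^1$; see also \cite[Proposition~5.2]{HZ}. By Lemma~\ref{lem:identities},
\[
 \ip\G{-w'''+6ww'}=N^2\int\big(\Phi'''\Theta(\chi)-\Phi'J_\Theta\big)
\]
for Schwartz $w$, and hence for $w\in H^1$ by continuity. This gives \eqref{eq:balance} with
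\[
 \mathcal R(t)=\int_0^t\Big(\frac{\eps^2}2\sum_jD^2\mathcal F[h_j,h_j]+\ip\G{F_0}-\ip{\G'}F\Big)\dd s .
\]

By \eqref{eq:decay}, the kernel of $D^2\mathcal F$ is bounded by $C\int\Phi(x)e^{-N|x-y|/2}e^{-N|x-y'|/2}\dd x$. Apply \eqref{eq:cov} for each $x$, and then \eqref{eq:m}. The trace term contributes at most
\[
 C\eps^2N^{-1}\int_0^\tau\!\!\int\Phi\,(K*m^2)\le C\eps^2R_N/N=C\nu N .
\]
By \eqref{eq:forcing} and \eqref{eq:passage}, the term $F_0$ contributes at most $C\eps^2\Lambda^2R_N\le C\Lambda^2\nu N$.

For the term $F$, we use $K(x-y)\le Ne^{\beta N(y-x)}$, \eqref{eq:chi-w}, and the bound on $I_N$ in \eqref{eq:tau0}. They give
\[
 |\chi'|\le CN^{-1}(K*w^2)^{1/2}\le C\eps\Lambda^{3/2}N^{-1}\omega^{-N/2}.
\]
Also $K*\omega^3\le CN\omega^N$. So \eqref{eq:Gbounds} and \eqref{eq:passage} yield
\begin{align*}
 \int_0^\tau|\ip{\G'}F|\dd s
 &\le C\eps\Lambda\int_0^\tau\!\!\int\Big[\frac{\eps\Lambda^{3/2}}N\big(\omega\,K*\Phi+N\omega^{N/2}\Phi\big)+\omega\,K*|\Phi'|\Big]\\
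 &\le C\big(\eps^2\Lambda^{5/2}R_N/N+\eps\Lambda\big)\le C\Lambda^3\nu N .
\end{align*}
The last step uses \eqref{eq:scales}.

Finally, \eqref{eq:cov} and $(K*\Phi)^2\le2K*\Phi$ give
\begin{equation}\label{eq:bracket}
 [\M]_\tau\le C\eps^2\sup_{t\le\tau}\norm{\dot\Theta(\chi)}_\infty^2\int_0^\tau\!\!\int\Phi\,(K*m^2).
\end{equation}
The double integral is at most $CR_N$, and $|\sinh\chi|\le2\eta$. This proves the bracket bounds. For the functional $\int\Phi w$ the Hessian vanishes, and the same estimates apply with $\G=\Phi$.
\end{proof}

Suppose that $(\Phi_i)_{i\in\Z}$ is a family of weights at scale $N$ with $\sum_i\Phi_i$ bounded independently of $\eps$. By \eqref{eq:bracket} and $\int m^2\le C$, the sum of the corresponding brackets is $O(\eps^2T)$. Lemma~\ref{lem:max} shows that, outside an event of probability $\eps^{-4}e^{-\Lambda^2/C}$, every member of the family satisfies
\begin{equation}\label{eq:errors}
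 \sup_{t\le\tau}(|\mathcal R|+|\M|)\le
 \begin{cases}C\Lambda^5\nu N&\text{if }\Theta=\cosh-1,\\ C\eta N&\text{in the other cases.}\end{cases}
\end{equation}
We will use $O(\Lambda)$ such families, so with high probability \eqref{eq:errors} holds for all of them.

\section{Uniformly local control of the wake}\label{sec:local}

For $N\in\Dy$ define the local size and the local flux
\[
 U_N=N[\chi_N^2]_{R_N},\qquad V_N=N\av{(\chi_N')^2}_{R_N}.
\]
They are finite by \eqref{eq:chi-w}. The choice of $R_N$ and \eqref{eq:norms} give
\begin{equation}\label{eq:slow}
 N^3\av{\chi_N^2}_{R_N}\le U_N/\Lambda .
\end{equation}

\begin{proposition}[Uniform smallness]\label{prop:local}
With high probability, $\tau=T$ and $\max_{N\in\Dy}(U_N+V_N)\le C\Lambda^5\nu$.
\end{proposition}
\begin{proof}
Fix a smooth function $\Psi$ with $\Psi=0$ on $(-\infty,-1]$, $\Psi=1$ on $[1,\infty)$, and $\Psi'>0$ on $(-1,1)$. Write $\Psi_{z,R}(x)=\Psi((x-z)/R)$. For $f\ge0$,
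\begin{equation}\label{eq:grid}
 \sup_{z\in R\Z}\int_0^\tau\!\!\int\Psi_{z,R}'\,f\ \asymp\ \av f_R .
\end{equation}
Let $B$ be a power of two, to be chosen independently of $\eps$. Constants $C_B$ may depend on it, and constants $C$ do not. We work on the event that \eqref{eq:errors} holds for the three families of weights introduced below, at every scale $N\in\Dy$.

\emph{Step 1: the flux controls the size.}
Use \eqref{eq:balance} with $\Theta=\cosh-1$ and
\[
 \Phi=\Psi_{z,R_N}-\Psi_{z+4R_N,R_N},\qquad z\in R_N\Z .
\]
Divide by $N$. The left side dominates $\frac N2\int\Phi\chi_N^2$. By \eqref{eq:Jbounds}, \eqref{eq:slow}, and $R_N^{-1}\le N$, the double integral is at most $C(V_N+U_N/\Lambda)$. Take the supremum over $z$ and $t$, and absorb $CU_N/\Lambda$. This gives
\begin{equation}\label{eq:step1}
 U_N\le C(V_N+\Lambda^5\nu).
\end{equation}

\emph{Step 2: the flux through a shorter window.}
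Put $R=R_N/B^2$. Use the same density at $t=\tau$, with
\[
 \Phi=\Psi_{z,R}-\Psi_{z+2R_N,R_N},\qquad z\in R\Z .
\]
The left side of \eqref{eq:balance} is nonnegative. On the rising part of $\Phi$ we use the lower bound in \eqref{eq:Jbounds}, and on the falling part the upper bound. All terms containing $\chi_N^2$ are bounded by $C_BU_N/\Lambda$, by \eqref{eq:norms}. With \eqref{eq:grid} we obtain
\begin{equation}\label{eq:step2}
 N\av{(\chi_N')^2}_{R_N/B^2}\le CV_N+C_B(U_N/\Lambda+\Lambda^5\nu).
\end{equation}
The coefficient of $V_N$ comes only from the falling part, so it is independent of $B$.

\emph{Step 3: comparison of scales.}
The map $f\mapsto[f^2]_R^{1/2}$ is a translation-invariant norm. Thus \eqref{eq:scale-bound} and Gronwall's inequality in $\log\kappa$ give
\begin{equation}\label{eq:gronwall}
 [\chi_\kappa^2]_R\le(\kappa/N)^C[\chi_N^2]_R\qquad(\kappa\ge N).
\end{equation}
Integrate the bound for $\partial_\kappa\chi'$ in \eqref{eq:scale-bound} from $N$ to $BN$. This yields
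\[
 N\av{(\chi_N'-\chi_{BN}')^2}_{R_N}\le C_B\frac{N^3T}{R_N}[\chi_N^2]_{R_N}=C_BU_N/\Lambda .
\]
If $BN\in\Dy$, apply \eqref{eq:step2} at scale $BN$, noting that $R_{BN}/B^2=R_N$. We get
\begin{equation}\label{eq:recursion}
 V_N\le\frac CBV_{BN}+C_B\Big(\frac{U_N+U_{BN}}\Lambda+\Lambda^5\nu\Big).
\end{equation}
If $BN\notin\Dy$, then $N>1/B$, and \eqref{eq:chi-w} gives $V_N\le CN^{-1}T\nu/R_N\le C_B\nu$.

Now fix $B$ so that $C/B\le1/2$ in \eqref{eq:recursion}. Insert \eqref{eq:step1} and take the maximum over $N$. For large $\Lambda$ we conclude that
\begin{equation}\label{eq:UV}
 \max_{N\in\Dy}(U_N+V_N)\le C\Lambda^5\nu .
\end{equation}

\emph{Step 4: the supremum of $\chi$.}
Let $N\in\Dy$ and $N\le\kappa\le2N$. Then $1/\kappa\le R_N$, so \eqref{eq:scale-bound} and \eqref{eq:gronwall} give
\[
 \norm{\kappa\partial_\kappa\chi}_\infty^2\le C\norm{K_\kappa*\chi_\kappa^2}_\infty\le C\kappa[\chi_\kappa^2]_{1/\kappa}\le CU_N .
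\]
For $\kappa\ge1$, \eqref{eq:chi-w} gives $\norm{\chi_\kappa}_\infty\le C\nu^{1/2}$. Integrating in $\log\kappa$ down from $\kappa=1$, we obtain
\[
 \sup_{t\le\tau}\sup_{\kappa\ge\kappa_0}\norm{\chi_\kappa}_\infty\le C\Lambda(\Lambda^5\nu)^{1/2}\le\eta/2 .
\]

\emph{Step 5: the time integral of $w^2$.}
Let $Y_N$ be the left side of \eqref{eq:grid} with $f=w^2$ and $R=R_N$. Suppose $2N\in\Dy$. For $z\in R_N\Z$, let $z^*$ be the point of $R_{2N}\Z=4R_N\Z$ in $[z+5R_N,z+9R_N)$, and put
\[
 \Phi=\Psi_{z,R_N}-\Psi_{z^*,R_{2N}} .
\]
Combine the balance laws for $w$ and $e^{-\chi}-1$ to form the density $\rho$ of \eqref{eq:rho}, with $\kappa=N$. This gives
\[
 3\int_0^\tau\!\!\int\Phi'w^2=-\int\Phi\rho(\tau)+\int_0^\tau\!\!\int\big(\Phi'''\rho+2N^2\Phi'J_-\big)+O(\eta N).
\]
Since $\rho\ge\chi''/2$, we have $-\int\Phi\rho\le C\eta/R_N\le C\eta N$. In the double integral, move the two derivatives in the term $\chi''/2$ onto $\Phi'''$. That term is bounded by $C\eta TR_N^{-4}\le C\eta N$. The others are bounded by $CN(U_N+V_N)\le C\eta N$. Hence
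\[
 Y_N\le Y_{2N}+C\eta N .
\]
For the largest $N\in\Dy$ we have $Y_N\le CT\nu/R_N\le C\nu$. Summation over $N$ gives $\av{w^2}_{1/\kappa_0}\le CY_{\kappa_0}\le C\eta$.

Steps 4 and 5 show that both inequalities in \eqref{eq:tau} are strict at $\tau$. Therefore $\tau=\tau_0$, and Lemma~\ref{lem:front} finishes the proof.
\end{proof}

\section{The effective potential and the adapted white noise}\label{sec:white}

In this section $\kappa=\kappa_0$ and $\chi=\chi_{\kappa_0}$. By \eqref{eq:liouville}, the spectrum of $H_w$ is governed by
\[
 p=-2\kappa^2\sinh\chi,\qquad\norm p_\infty\le C\kappa^2\eta\quad(t\le\tau).
\]

\subsection{The Brownian motion}
Define
\begin{equation}\label{eq:b}
 Z_t=-\frac\eps6\int_0^t\ip{\phi^*f_0(\cdot-a(s\wedge\tau_{\rm P}))}{\dd\mathcal W_s},\qquad b(y)=\ell Z_{\ell y/c_0}.
\end{equation}
Translations preserve the $L^2$ norm, so $[Z]_t=\eps^2\sigma^2t$. By L\'evy's theorem and \eqref{eq:ell}, $b$ is a standard Brownian motion.

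For $t\le\tau$, let $\Xi_t:\R\to\R$ be the continuous function with $\Xi_t(X(s))=Z_s$ for $0\le s\le t$ that is constant on each side of $[0,X(t)]$. For a continuous function $\Xi$ we write $\int f\dd\Xi=-\int f'\Xi\dd x$. Since $X$ is $C^1$, integration by parts gives $\int_0^tf(X)\dd Z=\int f\dd\Xi_t$ for smooth $f\in W^{1,1}$.

Divide $[0,T]$ into intervals of length $1/\kappa$, or of length $\ell/c_0$, and apply the Gaussian tail bound to the oscillation of $Z$ on each. With high probability, for all $t\le\tau$,
\begin{equation}\label{eq:modulus}
\begin{aligned}
 |\Xi_t(x)-\Xi_t(x')|&\le C\Lambda\eps\kappa^{-1/2}(1+\kappa|x-x'|)\le C\eta\kappa(1+\kappa|x-x'|),\\
 |b(y)-b(y')|&\le C\Lambda(1+|y-y'|)\qquad(0\le y,y'\le c_0T/\ell).
\end{aligned}
\end{equation}

\subsection{A sampling lemma}
Put $z_i=i/\kappa$ and $\varpi_i(x)=e^{-\kappa|x-z_i|}$. The following statement holds for any $\kappa>0$.

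\begin{lemma}\label{lem:sampling}
Suppose that $\Xi$ is continuous and $|\Xi(x)-\Xi(x')|\le\varrho(1+\kappa|x-x'|)$. Let $(\vartheta_i)_{i\in\Z}$ satisfy $\sum_i\vartheta_i=1$ and $|\vartheta_i|+\kappa^{-1}|\vartheta_i'|\le C\varpi_i$. Then, for $f\in C_c^1$,
\[
 \Big|\int f\dd\Xi-\sum_if(z_i)\int\vartheta_i\dd\Xi\Big|\le C\varrho\norm{f'}_1,\qquad
 \Big|\int f\dd\Xi\Big|\le C\varrho\big(\norm{f'}_1+\kappa\norm f_1\big).
\]
\end{lemma}
\begin{proof}
The first difference equals $-\sum_i\int[(f-f(z_i))\vartheta_i]'\,(\Xi-\Xi(z_i))\dd x$. Bound $|f(x)-f(z_i)|$ by the integral of $|f'|$ between $z_i$ and $x$, and use Fubini's theorem. The $i$th term is then at most $C\varrho\int|f'|(1+\kappa|x-z_i|)\varpi_i\dd x$. Summing proves the first estimate. The second follows from $|\int\vartheta_i\dd\Xi|\le C\varrho$ and
\begin{equation}\label{eq:riemann}
 \sum_i|f(z_i)|\le\kappa\norm f_1+\norm{f'}_1 .\qedhere
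\end{equation}
\end{proof}

\subsection{Comparison of the potentials}
Put $\delta=\Lambda^5\nu^{1/12}$, so that $\eta\le\delta\to0$.

\begin{proposition}\label{prop:white}
With high probability, for all $t\le T$ and all $f\in W^{1,1}(\R)$,
\begin{equation}\label{eq:white}
 \Big|\int fp(t)\dd x-\int f\dd\Xi_t\Big|\le C\delta\big(\ell^{-2}\norm f_1+\ell^{-1}\norm{f'}_1\big).
\end{equation}
\end{proposition}
\begin{proof}
The functions $\theta_i=\Psi_{z_i,1/\kappa}-\Psi_{z_{i+1},1/\kappa}$ are weights at scale $\kappa_0$ and form a partition of unity. Apply Proposition~\ref{prop:balance} to them with $\Theta=-2\sinh$. Denote the gradients by $\G_i$ and the martingales by $\M_i$. When $\chi=0$, formula \eqref{eq:gradient} reduces to
\[
 \vartheta_i=\theta_i*\big(\kappa e^{-2\kappa|\cdot|}\big).
\]
Both $(\theta_i)$ and $(\vartheta_i)$ satisfy the hypotheses of Lemma~\ref{lem:sampling}. Since $|\chi|\le\eta$, \eqref{eq:decay} gives $|E-e^{-2\kappa|x-y|}|\le C\eta e^{-\kappa|x-y|}$. Hence $|\G_i-\vartheta_i|\le C\eta\varpi_i$.

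We compare $\M_i$ with $\int\vartheta_i(X)\dd Z$. The part $w\phi e_j$ of $h_j$ has bracket density at most $C\eps^2\int\varpi_i^2w^2$. For the part $\zeta_j$, note that
\[
 |\G_i(y)-\vartheta_i(X)|\le C(\eta+\kappa|y-X|)e^{\kappa|y-X|}\varpi_i(X),\qquad\kappa\le\eta .
\]
Together with \eqref{eq:forcing} and \eqref{eq:source-mass}, this gives
\[
 \Big\|\sum_j\ip{\G_i}{\zeta_j}e_j+\frac16\vartheta_i(X)\,\phi^*f_0(\cdot-a)\Big\|_2\le C\eta\,\varpi_i(X).
\]
By \eqref{eq:tau} and $\dot X\ge c_0/2$, the bracket of $\M_i-\int\vartheta_i(X)\dd Z$ at time $\tau$ is therefore at most
\[
 C\eps^2\kappa^{-1}(\Lambda\eta+\eta^2)\le C\Lambda^5\nu^{3/2}\kappa^2 .
\]
The sum of these brackets over $i$ is $O(\eps^2T)$. By Lemma~\ref{lem:max}, with high probability all these differences are at most $C\Lambda^{7/2}\nu^{3/4}\kappa$.

The flux term in \eqref{eq:balance} is bounded by $C\kappa(U_\kappa+V_\kappa)$. Proposition~\ref{prop:local} now shows that, with high probability, for all $i$ and all $t\le T$,
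\begin{equation}\label{eq:cells}
 \Big|\int\theta_ip(t)\dd x-\int\vartheta_i\dd\Xi_t-\int_0^t\!\!\int\theta_i'''p\Big|\le C\Lambda^5\nu^{3/4}\kappa .
\end{equation}

Let $f\in C_c^1$. Multiply the expression in \eqref{eq:cells} by $f(z_i)$, sum over $i$, and use \eqref{eq:riemann}. Lemma~\ref{lem:sampling} applies with $\varrho=C\eta\kappa$ both to a primitive of $p(t)$ and to $\Xi_t$. It replaces the first two sums by the two integrals in \eqref{eq:white}, with error $C\eta\kappa\norm{f'}_1$.

For the third sum, $\sum_i\theta_i'''=0$ implies $\norm{\sum_if(z_i)\theta_i'''}_1\le C\kappa^2\norm{f'}_1$. Its contribution is at most $CT\kappa^4\eta\norm{f'}_1\le C\eta\kappa\norm{f'}_1$. The left side of \eqref{eq:white} is thus bounded by
\[
 C\Lambda^5\big(\nu^{3/4}\kappa^2\norm f_1+\nu^{1/2}\kappa\norm{f'}_1\big).
\]
Since $\kappa\le C\nu^{-1/3}\ell^{-1}$, this proves \eqref{eq:white} for $f\in C_c^1$. The general case follows by density.
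\end{proof}

\section{Spectral comparison and proof of the main theorem}\label{sec:spectral}

We work on the event that $\tau=T$ and that \eqref{eq:modulus} and \eqref{eq:white} hold. It has high probability. Fix $t\le T$, and put
\[
 L=c_0t/\ell,\qquad x_*=a(t)-\Lambda^2 .
\]
For $\alpha\in\R$, let $H^\alpha$ be the operator with form $\mathfrak h_\alpha(\psi)=\int((\psi')^2+w\psi^2)+\alpha\psi(x_*)^2$. Let $\lambda_1^\alpha\le\lambda_2^\alpha\le\dots\le0$ be its min--max values. The point interaction will account for the passage through the primary soliton.

\subsection{The wake and the Anderson Hamiltonian}
\begin{lemma}\label{lem:forms}
If $|\alpha|\le\eps\Lambda^7$, then for all $j\ge1$,
\[
 |\ell^2\lambda_j^\alpha-\mu_j(L)|\le C\delta\Lambda^2,\qquad\mu_j(L)\ge-C\Lambda^2 .
\]
\end{lemma}
\begin{proof}
Define an increasing bijection $\mathsf y$ of $\R$ by $\mathsf y(X(s))=c_0s/\ell$ for $0\le s\le t$, with slope $1/\ell$ outside $[0,X(t)]$. Then $\ell\mathsf y'=1+O(\eta)$. The formula
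\[
 \psi=\ell^{-1/2}e^{\chi/2}\,\varphi\circ\mathsf y,\qquad\chi=\chi_{\kappa_0}(t),
\]
defines a linear bijection $\varphi\mapsto\psi$ of $H^1$, with $\norm\psi_2^2=(1+O(\eta))\norm\varphi_2^2$. For $f=\ell^{-1}\varphi^2\circ\mathsf y$ we have
\[
 \int f\dd\Xi_t=\ell^{-2}\int_0^L\varphi^2\dd b,\qquad
 \norm f_1+\ell\norm{f'}_1\le C\norm\varphi_{H^1}^2 .
\]
Also $\ell^2|\alpha|\psi(x_*)^2\le C\ell|\alpha|\norm\varphi_{H^1}^2$, and $\ell|\alpha|\le C\eps^{1/3}\Lambda^7\le\delta$. Hence \eqref{eq:liouville} and \eqref{eq:white} give
\begin{equation}\label{eq:forms}
 |\ell^2\mathfrak h_\alpha(\psi)-\mathfrak a_L(\varphi)|\le C\delta\norm\varphi_{H^1}^2 .
\end{equation}

Apply Lemma~\ref{lem:sampling} with $\kappa=1$ to $b$, frozen outside $[0,L]$. By \eqref{eq:modulus},
\[
 \Big|\int_0^L\varphi^2\dd b\Big|\le\tfrac12\norm{\varphi'}_2^2+C\Lambda^2\norm\varphi_2^2 .
\]
Thus $\norm\varphi_{H^1}^2\le2\mathfrak a_L(\varphi)+C\Lambda^2\norm\varphi_2^2$, and $-C\Lambda^2\le\mu_j(L)\le0$. Inserting this in \eqref{eq:forms} gives
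\[
 (1-C\delta)\mathfrak a_L(\varphi)-C\delta\Lambda^2\norm\varphi_2^2\le\ell^2\mathfrak h_\alpha(\psi)
 \le(1+C\delta)\mathfrak a_L(\varphi)+C\delta\Lambda^2\norm\varphi_2^2 .
\]
The min--max principle proves the lemma.
\end{proof}

\subsection{Restoring the primary soliton}
The soliton potential is reflectionless and has a resonance at zero energy. It therefore adds one eigenvalue and barely moves the small ones.

\begin{lemma}\label{lem:soliton}
With $\alpha_*=\eps\Lambda^7$, we have $\lambda_j^{-\alpha_*}-\eps^2\le\lambda_j(t)\le\lambda_j^{\alpha_*}+\eps^2$ for all $j\ge1$.
\end{lemma}
\begin{proof}
Use the variable $y=x-a(t)$, and put $R=\Lambda^2$ and $\gamma=\sqrt c/2$. Then $\Hs(u)=H_w-2\gamma^2\sech^2(\gamma y)$. Let $\widetilde\Hs$ be obtained by deleting the last term on $y<-R$. The two operators differ by at most $\eps^2$ in norm.

Choose $N\in\Dy$ with $1/2<NR\le1$. The bound on $I_N$ and the Cauchy--Schwarz inequality give
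\begin{equation}\label{eq:front-L1}
 \int_{-R}^\infty(1+R+y)|w|\dd y\le C\eps\Lambda^{11/2}.
\end{equation}
Let $0<\kappa\le\gamma/2$ and $D=-\partial_y+\gamma\tanh(\gamma y)$. For the soliton potential alone, the solutions at energy $-\kappa^2$ are spanned by $De^{\pm\kappa y}$. The solution $\psi=e^{-\kappa y}n(y)$ of $(\widetilde\Hs+\kappa^2)\psi=0$ that decays at $+\infty$ thus satisfies, for $y\ge-R$,
\[
 n(y)=\kappa+\gamma\tanh(\gamma y)+\int_y^\infty\Pi(y,y')w(y')n(y')\dd y',\qquad
 \Pi=\frac{e^{-\kappa(y'-y)}}{\gamma^2-\kappa^2}\,D_yD_{y'}\frac{\sinh\kappa(y'-y)}\kappa .
\]
Here $\Pi(y,y)=0$ and $|\Pi|+|\partial_y\Pi|\le C(1+y'-y)$, uniformly in $\kappa$. By \eqref{eq:front-L1}, $n$ is within $\eps\Lambda^6$ of $\kappa+\gamma\tanh(\gamma y)$ in $C^1([-R,\infty))$. It follows that $\psi$ has exactly one zero on $[-R,\infty)$, and
\[
 (\psi'/\psi)(-R)=-\kappa+O(\eps\Lambda^6).
\]
The same argument with the free kernel applies to the decaying solution of $H_w+\kappa^2$. That solution has no zero on $[-R,\infty)$, and its logarithmic derivative at $-R$ obeys the same estimate.

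Consequently, for some $\alpha=\alpha(\kappa)\in[-\alpha_*,\alpha_*]$, the solutions of $\widetilde\Hs+\kappa^2$ and $H^\alpha+\kappa^2$ that decay at $+\infty$ are proportional on $y\le-R$. By Sturm's oscillation theorem \cite[Chapter~14]{Wei}, the number of zeros of such a solution is the number $\mathsf n(\cdot)$ of eigenvalues below $-\kappa^2$. The theorem applies to $H^\alpha$, since conjugation by a positive function with a suitable corner at $x_*$ removes the point interaction. Thus $\mathsf n(\widetilde\Hs)=1+\mathsf n(H^\alpha)$. By monotonicity in $\alpha$,
\[
 1+\mathsf n(H^{\alpha_*})\le\mathsf n(\widetilde\Hs)\le1+\mathsf n(H^{-\alpha_*})\qquad(0<\kappa\le\gamma/2).
\]
By Lemma~\ref{lem:forms}, $H^{\pm\alpha_*}$ have no spectrum below $-C\Lambda^2\ell^{-2}>-\gamma^2/4$. Hence the $(j+1)$st min--max value of $\widetilde\Hs$ lies between $\lambda_j^{-\alpha_*}$ and $\lambda_j^{\alpha_*}$.
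\end{proof}

\subsection{Assembly of the proof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Propositions~\ref{prop:local} and~\ref{prop:white} and the estimates \eqref{eq:modulus} hold on an event of high probability that does not depend on $t$ or $j$. On this event, Lemmas~\ref{lem:forms} and~\ref{lem:soliton} give, for all $t\le T$ and $j\ge1$,
\[
 |\ell^2\lambda_j(t)-\mu_j(c_0t/\ell)|\le C\Lambda^7(\Lambda S)^{1/12}+\eps^2\ell^2\le\Lambda^8S^{1/12}.
\]
Since $S\le\Lambda^{-108}$, the right side is at most $1/\Lambda$.
\end{proof}

\section{Statistics of the gas}\label{sec:statistics}

Let $\mu_j^{\rm D}(L)$ and $\mu_j^{\rm N}(L)$ be the eigenvalues of $-\partial_y^2+b'$ on $[0,L]$ with Dirichlet and Neumann conditions. We use two known results as $L\to\infty$.

First, by \cite{FN}, for every $E\in\R$,
\begin{equation}\label{eq:FN}
 \frac1L\#\{j:\mu_j^{\rm D}(L)\le E\}\longrightarrow
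 \Big(\sqrt{2\pi}\int_0^\infty x^{-1/2}e^{-2Ex-x^3/6}\dd x\Big)^{-1}\quad\text{almost surely}.
\end{equation}
Second, by \cite[Theorems~1 and~4]{DL}, the sequence $(4\sqrt{a_L}(\mu_j^{\rm D}+a_L))_{j\ge1}$ converges in law to a Poisson process with intensity $e^x\dd x$. Moreover, $\sqrt{a_L}(\mu_j^{\rm D}-\mu_j^{\rm N})\to0$ in probability for each $j$.

\begin{proof}[Proof of Corollary~\ref{cor:gas}]
Dirichlet--Neumann bracketing for \eqref{eq:anderson} gives
\begin{equation}\label{eq:bracketing}
 \min(\mu_j^{\rm N},0)\le\mu_j\le\min(\mu_j^{\rm D},0).
\end{equation}
The Dirichlet form domain has codimension two in the Neumann form domain, so the two counting functions differ by at most two. Hence \eqref{eq:FN} also holds for the $\mu_j(L)$ when $E<0$. Its limit is continuous in $E$ and equals $\mathcal N(\theta)$ at $E=-\theta/4$. Theorem~\ref{thm:main} with $T=T_\eps$ gives $\sup_j|\ell^2C_j(t)+4\mu_j(L)|\le4/\Lambda$ with high probability. This proves the first assertion.

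By \eqref{eq:bracketing}, the Poisson limit holds for $(4\sqrt{a_L}(\mu_j+a_L))_{j\ge1}$. Since $L\le\eps^{-2}$, we have $\sqrt{a_L}/\Lambda\le C\Lambda^{-2/3}\to0$. We may therefore replace $4\mu_j$ by $-\ell^2C_j(t)$. Finally,
\[
 4a_L\ell^{-2}\sim4\Big(\frac{3\eps^2\sigma^2}{8c_0}\log L\Big)^{2/3}=\big(3\eps^2\sigma^2c_0^{-1}\log L\big)^{2/3},
\]
which gives the asymptotics of $C_1(t)$.
\end{proof}

\end{document}
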